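\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\vol}{{\rm vol}}
\begin{document}

\noindent
{\LARGE\bf On the Translative Packing Density of Octahedra}

\vspace{0.6cm}
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} In 1904 Minkowski showed that the densest lattice packings of a regular octahedron $O$ have density $18/19$. For arbitrary packings by translates of $O$, the best upper bound so far was $0.9729\cdots$. This paper proves that
$$\delta^t(O)={18\over 19}=0.9473684\cdots ,$$
and that Minkowski's packings are the only periodic translative packings of this density. The proof attaches a shadow to every face of every octahedron and moves volume between the shadows by an explicit rule. It uses no computer. As an application, we obtain a sharp bound for Lee codes of length three.

\vspace{0.9cm}\noindent
{\large\bf 1. Introduction}

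\vspace{0.4cm}\noindent
The last part of Hilbert's 18th problem \cite{hilb} asks for the densest packings of equal solids of a given shape, either in arbitrary or in prescribed position. For a convex body $K$ in $\mathbb{E}^3$, write $\delta^l(K)$, $\delta^t(K)$ and $\delta^c(K)$ for the largest densities of its lattice packings, its translative packings and its congruent packings. Then
$$\delta^l(K)\le \delta^t(K)\le \delta^c(K)\le 1.\eqno (1.1)$$

The lattice problem is well understood. Minkowski \cite{mink} developed a general method for it in 1904 and applied the method to the regular octahedron $O$, obtaining
$$\delta^l(O)={18\over 19}.\eqno (1.2)$$
Betke and Henk \cite{betk} later turned his method into an algorithm for all three-dimensional polytopes.

Much less is known without the lattice assumption. In the plane, Rogers \cite{roge51} proved that translative packings of a convex domain are never denser than its best lattice packings. In space, the corresponding statement for the ball is Kepler's conjecture, which was proved by Hales and Ferguson \cite{hale} with extensive computer calculations. In 2009, Torquato and Jiao \cite{torq} conjectured that every centrally symmetric Platonic or Archimedean solid is packed most densely by a lattice. For the octahedron, Gravel, Elser and Kallus \cite{grav} obtained $\delta^c(O)\le 1-1.4\times 10^{-12}$.

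For translative packings, Zong \cite{zong14} introduced a local method which measures the empty shadow behind each body. It gave upper bounds for the tetrahedron and the cuboctahedron. Dostert, Guzm\'an, de Oliveira Filho and Vallentin \cite{dost} improved these bounds by the linear programming method of Cohn and Elkies \cite{cohn}, and proved
$$0.9473\cdots \le \delta^t(O)\le 0.9729\cdots .\eqno (1.3)$$
A computer approach to the exact densities, including the octahedral case, was proposed in \cite{zong18}.

\medskip
In this paper we close the gap in (1.3). This proves the translative case of the Torquato--Jiao conjecture for the octahedron. A packing $O+X$ is called {\it periodic} if $X$ is a finite union of cosets of a three-dimensional lattice.

\medskip\noindent
{\bf The Main Theorem.}
$$\delta^t(O)={18\over 19}.$$
{\it Moreover, every periodic translative packing of $O$ with this density is obtained from Minkowski's lattice packing by a translation and a symmetry of $O$.}

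\medskip
Minkowski's lattice also yields codes in the Lee metric (see \cite{etzi}). The theorem shows that no code, linear or not, improves on them.

\medskip\noindent
{\bf Corollary 1.1.} {\it If $d\le q$, a code in $(\mathbb{Z}/q\mathbb{Z})^3$ of minimum Lee distance at least $d$ has at most ${108\over 19}(q/d)^3$ words. This bound is attained whenever $d=6k$ and $38k$ divides $q$.}

\medskip
The idea of using shadows comes from \cite{zong14}, where its planar form is attributed to L. Fejes T\'oth. Correcting a local inequality by terms which cancel on average is also a known device, used for example in \cite{hale}. Our argument has two new ingredients. First, we regard the octahedron as a section of a four-dimensional cube and cast the shadows along the four coordinate axes. Each shadow is then determined by at most four other octahedra. Second, a shadow can be too small only when two of these octahedra are nearly in a degenerate contact with each other. Such a contact produces a surplus on a face of one of them, and we move this surplus back.

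\medskip\noindent
{\bf Remark 1.1.} {\it Our method needs the octahedra to be parallel. It does not determine $\delta^c(O)$.}

\vspace{0.9cm}\noindent
{\large\bf 2. Methodology and Terminology}

\vspace{0.4cm}\noindent
We work in the three-dimensional space
$$E=\{ {\bf y}\in \mathbb{R}^4:\ y_1+y_2+y_3+y_4=0\}$$
and take
$$O=\left\{ {\bf y}\in E:\ \| {\bf y}\|_\infty \le \tfrac32\right\}.$$
This is a regular octahedron, because it is the image of $\{|\xi_1|+|\xi_2|+|\xi_3|\le 3\}$ under the similarity
$$(\xi_1,\xi_2,\xi_3)\mapsto \tfrac12(\xi_1+\xi_2+\xi_3,\ \xi_1-\xi_2-\xi_3,\ -\xi_1+\xi_2-\xi_3,\ -\xi_1-\xi_2+\xi_3).\eqno (2.1)$$
The system $O+X$ is a packing if and only if $\|{\bf u}-{\bf v}\|_\infty\ge 3$ for all distinct ${\bf u},{\bf v}\in X$.

Volume in $E$ is normalized to be six times the Lebesgue measure in any three of the coordinates. Thus $\vol (O)=6^3-4\cdot 3^3=108$. Minkowski's packing lattice is
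$$\Lambda=\{ {\bf y}\in E\cap\mathbb{Z}^4:\ y_1+7y_2+11y_3\equiv 0\ ({\rm mod}\ 19)\}.$$
It has determinant $6\cdot 19=114$ and the basis
$$(3,0,-2,-1),\qquad (-2,3,0,-1),\qquad (0,-2,3,-1).\eqno (2.2)$$

By repeating a large finite part of a packing, one sees that $\delta^t(O)$ is the supremum of the densities of the periodic packings. From now on $O+X$ is therefore a periodic packing, and all averages are taken over one period. We have to show that the empty volume per octahedron is at least $6$. As usual, $t_+=\max\{t,0\}$.

\bigskip
A {\it face} of the packing is a triple $f=({\bf u},j,\varepsilon)$ with ${\bf u}\in X$, $j\in\{1,2,3,4\}$ and $\varepsilon=\pm1$. We give a point ${\bf y}\in E$ the three coordinates
$$z_l=\varepsilon (y_l-u_l)+\tfrac32,\qquad l\not= j,$$
and the {\it height}
$$\tau=\varepsilon(y_j-u_j)-\tfrac32=3-\sum_{l\not= j}z_l.$$
When only one face is discussed, the indices $l\not= j$ are renamed $1,2,3$. The triangle $\{ {\bf z}\ge 0,\ \tau=0\}$ is a facet of $O+{\bf u}$, and
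$$L(f)=\{ {\bf z}\ge 0:\ 0\le \tau\le 1\}$$
is a layer standing on it. If ${\bf q}\ge 0$ and $s=3-q_1-q_2-q_3\ge 0$, we call $\{ {\bf z}\in L(f):\ {\bf z}\ge {\bf q}\}$ a {\it corner of size $s$}. Its volume is
$$\phi(s)=s^3-(s-1)_+^3.$$
In particular, $\vol(L(f))=19$.

A point ${\bf c}\in X$ is a {\it neighbor} of $f$ if the vector ${\bf d}=\varepsilon({\bf c}-{\bf u})$ satisfies $3\le d_j<5$ and $|d_l|<3$ for all $l\not= j$. In that case ${\bf u}$ is a neighbor of $({\bf c},j,-\varepsilon)$, with the same vector ${\bf d}$. We call $g({\bf c})=d_j-3$ the {\it gap} of ${\bf c}$, and put $s_l({\bf c})=-d_l$. Then
$$s_1+s_2+s_3=3+g,\qquad |s_l|<3,\qquad 0\le g<2.\eqno (2.3)$$
The {\it box} of ${\bf c}$ is
$$B({\bf c})=\{ {\bf z}\in [0,3]^3:\ 0\le z_l+s_l\le 3\ \mbox{ for }\ l=1,2,3\}.$$
Its center has height $g/2$. We define the {\it shadow} of $f$ and its volume by
$$D(f)=L(f)\setminus \bigcup_{\bf c}\left\{ {\bf z}\in B({\bf c}):\ \tau\ge \tfrac12 g({\bf c})\right\},\qquad \mu(f)=\vol (D(f)),$$
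where ${\bf c}$ runs over the neighbors of $f$.

\medskip\noindent
{\bf Lemma 2.1.} {\it If $\overline{\mu}$ is the average of $\mu(f)$ over all faces, then the density of $O+X$ is at most $108/(108+2\overline\mu)$.}

\medskip\noindent
{\bf Proof.} Fix $j$. We show that the octahedra and the shadows of the faces $({\bf u},j,\pm1)$ are pairwise disjoint, up to null sets. Let ${\bf y}$ be an interior point of $L({\bf u},j,\varepsilon)$, of height $\tau$.

If ${\bf y}\in O+{\bf c}$, then ${\bf d}=\varepsilon({\bf c}-{\bf u})$ satisfies $|d_l|<3$ for $l\not= j$ and $0<d_j\le 3+\tau$. So ${\bf c}$ is a neighbor of gap at most $\tau$ whose box contains ${\bf y}$, and ${\bf y}$ is not in the shadow.

If ${\bf y}\in L({\bf c},j,\varepsilon)$, then $\|{\bf c}-{\bf u}\|_\infty<3$ and hence ${\bf c}={\bf u}$.

If ${\bf y}\in L({\bf c},j,-\varepsilon)$, with height $\tau'$ there, then ${\bf u}$ and ${\bf c}$ are mutual neighbors of gap $\tau+\tau'$, and ${\bf y}$ lies in both boxes. One of the two heights is at least half of the gap. So ${\bf y}$ lies in at most one of the two shadows.

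Averaging over the four values of $j$ gives the lemma. \hfill$\Box$

\medskip
Thus we have to prove $\overline\mu\ge 3$. By (2.3), at most one of the numbers $s_l({\bf c})$ is negative. If none is, we say that ${\bf c}$ has {\it type $H$}. If $s_k({\bf c})<0$, we say that it has {\it type $P_k$}, or simply type $P$. Whenever $s_l({\bf c})\ge 0$, we call
$$p_l({\bf c})=3-s_l({\bf c})$$
a {\it side} of ${\bf c}$. For a neighbor of type $P_k$ we also put
$$x({\bf c})=-s_k({\bf c}),\qquad h({\bf c})=x({\bf c})+g({\bf c})=3-\sum_{l\not= k}p_l({\bf c}).$$
For example, the box is $[0,p_1]\times[0,p_2]\times[0,p_3]$ for type $H$, and $[0,p_1]\times[0,p_2]\times[x,3]$ for type $P_3$. We say that a neighbor ${\bf v}$ of type $P_k$ {\it lies over} a neighbor ${\bf c}$ of another type if $p_k({\bf c})\le x({\bf v})$.

\medskip\noindent
{\bf Lemma 2.2.} {\it Of any two neighbors of a face, one lies over the other. In particular, a face has at most one neighbor of each of the four types, their boxes do not overlap, and every neighbor of type $P$ lies over the neighbor of type $H$, if there is one.}

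\medskip\noindent
{\bf Proof.} The two gaps differ by less than $3$. So the packing condition gives $s_k({\bf c})-s_k({\bf v})\ge 3$ for some $k$ and some order of the two neighbors. By (2.3), this means that $s_k({\bf v})<0<s_k({\bf c})$ and $p_k({\bf c})\le x({\bf v})$. \hfill$\Box$

\medskip\noindent
{\bf Example 2.1.} {\it Every face of $O+\Lambda$ has either the single neighbor with $(s_1,s_2,s_3)=(1,1,1)$ or, for some order of the indices, the two neighbors $(0,1,2)$ and $(2,2,-1)$. In both cases the shadow consists of three corners of size $1$, and $\mu(f)=3$.}

{\it In other packings a shadow can be smaller. The two neighbors $(\frac34,\frac34,\frac32)$ and $(\frac94,\frac94,-\frac32)$ leave four corners of size $\frac34$, so that $\mu(f)=\frac{27}{16}$.}

\bigskip
Now we describe how volume is moved. For $s,h,m\ge 0$, define
$$\rho(s)=\begin{cases}3s-s^3,& s\le 1,\\ 2,& s\ge 1,\end{cases}\qquad\quad \kappa(h,m)=\rho(h+m)-\rho(h).$$
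The function $\rho$ is concave and nondecreasing, and
$$\phi(s)=3s-\rho(s)+3(s-1)_+^2.\eqno (2.4)$$
Hence $\kappa$ is nonincreasing in $h$ and nondecreasing in $m$. It vanishes for $h\ge 1$, and $\kappa(h,m)\le\min\{\rho(m),\,2-\rho(h)\}$. For $\gamma,m\ge 0$ and real $\delta$, put
$$w(\gamma,\delta,m)=\begin{cases}\kappa(\gamma-\delta,m),& \delta<0,\\ \min\{\kappa(\gamma,m),\ (\rho(m)-\rho(\delta))_+\},& \delta\ge 0.\end{cases}\eqno (2.5)$$

Let ${\bf c}$ be a neighbor of $f$, and let $l$ be an index such that ${\bf c}$ has sides at both other indices. If $m$ is the shorter of these two sides, we call
$$w(g({\bf c}),s_l({\bf c}),m)$$
the {\it toll of ${\bf c}$ at $l$}. A neighbor of type $H$ has three tolls, which all vanish if its gap is at least $1$. A neighbor of type $P$ has the single toll $\kappa(h({\bf c}),m)$. Let $W^-(f)$ be the sum of all tolls of all neighbors of $f$.

Next, suppose that a neighbor ${\bf v}$ of type $P_k$ lies over ${\bf c}$, and put
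$$\gamma=x({\bf v})-p_k({\bf c}),\qquad \delta=g({\bf c})-g({\bf v}),\qquad m=\min_{l\not= k}\{p_l({\bf v})+s_l({\bf c})\}.\eqno (2.6)$$
We say that ${\bf c}$ {\it supports} ${\bf v}$ if $\gamma<2$ and
$$0\le s_l({\bf v})-s_l({\bf c})<3\quad\mbox{for both indices } l\not= k.\eqno (2.7)$$
In this case we put $W({\bf v},{\bf c})=w(\gamma,\delta,m)$. For all other ordered pairs of neighbors we put $W({\bf v},{\bf c})=0$. Let $W^+(f)$ be the sum of all these numbers.

\medskip\noindent
{\bf Lemma 2.3.} {\it The average of $W^+(f)$ is at most the average of $W^-(f)$.}

\medskip\noindent
{\bf Proof.} Here we use the original indices. Suppose that ${\bf c}$ supports a neighbor ${\bf v}$ of type $P_k$ on the face $f=({\bf u},j,\varepsilon)$. The vector $-\varepsilon({\bf c}-{\bf v})$ has the entry $3+\gamma$ at $k$, the entry $-\delta$ at $j$, and the entries $s_l({\bf c})-s_l({\bf v})$ at the two remaining indices. Hence ${\bf c}$ is a neighbor of the face $({\bf v},k,-\varepsilon)$. There it has gap $\gamma$, $s_j=\delta$, and the sides $p_l({\bf v})+s_l({\bf c})$. So $W({\bf v},{\bf c})$ is its toll at $j$. We say that $f$ {\it collects} this toll.

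The toll determines ${\bf v}$, ${\bf c}$, $k$, $j$ and $\varepsilon$. By Lemma 2.2 it also determines ${\bf u}$, which is the neighbor of type $P_k$ of the face $({\bf v},j,-\varepsilon)$. Therefore no toll is collected twice. \hfill$\Box$

\medskip
In view of Lemmas 2.1 and 2.3, it remains to prove $\mu(f)+W^+(f)-W^-(f)\ge 3$ for each face.

\vspace{0.9cm}\noindent
{\large\bf 3. Octahedral Packings, Corners and Slabs}

\vspace{0.4cm}\noindent
In this section and the next one the face $f$ is fixed. Its neighbor of type $P_k$, if there is one, is denoted by ${\bf v}_k$. We write
$$\theta(s)=\min\{1,s^2\}.$$
The first lemma estimates how much of a corner a neighbor of type $P$ can remove.

\medskip\noindent
{\bf Lemma 3.1.} {\it Let $R=\{{\bf z}\in L(f):\ {\bf z}\ge {\bf q}\}$ be a corner of size $s$. Let $0\le a\le b$ and $h^*=s-a-b\ge 0$, and put
$$\Pi=\{{\bf z}\in R:\ z_1\le q_1+a,\ z_2\le q_2+b\},\qquad \lambda=\min\{\kappa(h^*,a),\ \theta(s)\rho(a)\}.$$
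Then}
$$\vol(R\setminus\Pi)\ge 3s-\rho(s)-\lambda+\tfrac32(a+b-2)_+^2.$$

\medskip\noindent
{\bf Proof.} The set $R\setminus \Pi$ is the union of two corners of sizes $s-a$ and $s-b=h^*+a$, whose intersection has size $h^*$. By (2.4), its volume is
$$3s-\rho(s-a)-\kappa(h^*,a)+3\left[(s-a-1)_+^2+(s-b-1)_+^2-(h^*-1)_+^2\right].$$
The bracket is nonnegative. If $a+b>2$, then $h^*<1$, and the bracket is at least $\frac12(a+b-2)^2$. This proves the lemma with $\kappa(h^*,a)$ in place of $\lambda$, which suffices when $s\ge 1$.

If $s\le 1$, then $\vol(R)=3s-\rho(s)$. Increasing $b$ to $s-a$, we get $\vol(\Pi)\le 3a(s-a)s\le s^2\rho(a)$. \hfill$\Box$

\medskip
Now we single out a neighbor ${\bf c}$ with gap $g<1$, of type $H$ or $P_3$. We associate with it a region $U$, corners $R_k$ of sizes $\sigma_k$, and a number $Q$.

If ${\bf c}$ has type $H$, let
$$U=L(f),\qquad R_k=U\cap\{z_k\ge p_k({\bf c})\},\qquad \sigma_k=s_k\qquad (k=1,2,3),$$
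$$Q=s_1s_2+s_1s_3+s_2s_3-3g.$$
If ${\bf c}$ has type $P_3$, with $x=x({\bf c})$, $a=p_1({\bf c})$ and $b=p_2({\bf c})$, let
$$U=L(f)\cap\{z_3\ge x\},\qquad R_k=U\cap\{z_k\ge p_k({\bf c})\}\qquad (k=1,2),$$
$$\sigma_1=b+g,\qquad \sigma_2=a+g,\qquad Q=ab.$$

By Lemma 2.2, any other neighbor whose box meets the interior of $U$ is some ${\bf v}_k$ lying over ${\bf c}$. Its box meets $U$ inside the prism
$$\Pi_k=\{{\bf z}\in R_k:\ z_l\le p_l({\bf v}_k)\ \mbox{ for both }\ l\not= k\}.$$
In this case we put
$$G_k=\vol(R_k\setminus\Pi_k)+W({\bf v}_k,{\bf c}).$$
If there is no such ${\bf v}_k$, we put $\Pi_k=\emptyset$ and $G_k=\vol(R_k)$.

\medskip\noindent
{\bf Lemma 3.2.} {\it We have
$$\vol(D(f)\cap U)+\sum_kW({\bf v}_k,{\bf c})\ge 3gQ-g^3+\sum_kG_k,\eqno (3.1)$$
$$G_k\ge 3\sigma_k-\rho(\sigma_k)-\theta(\sigma_k)\rho(g).\eqno (3.2)$$
If ${\bf c}$ has type $H$ and $h({\bf v}_k)<1$, then $\frac32(1-h({\bf v}_k))^2$ can be added to the right side of $(3.2)$.}

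\medskip\noindent
{\bf Proof.} The part of $B({\bf c})$ with $\tau\ge g/2$ is exactly half of the box. Remove it from the tetrahedron $\{{\bf z}\ge 0,\ \tau\ge 0\}$ for type $H$, and from $\{{\bf z}\ge (0,0,x),\ \tau\ge 0\}$ for type $P_3$. The remaining volume is given by the identities
\begin{align*}
27-3(3-s_1)(3-s_2)(3-s_3)&=s_1^3+s_2^3+s_3^3+3gQ-g^3,\\
(a+b+g)^3-3ab(a+b+g)&=(a+g)^3+(b+g)^3+3abg-g^3,
\end{align*}
the first of which uses (2.3). The remaining points with $\tau>1$ lie outside $B({\bf c})$, so their volume is at most $\sum(\sigma_k-1)_+^3$. Hence ${\bf c}$ leaves a volume of at least $\sum \vol(R_k)+3gQ-g^3$ in $U$. The other neighbors remove at most $\sum\vol(\Pi_k)$. This proves (3.1).

If $\Pi_k=\emptyset$, then (3.2) follows from (2.4). Otherwise we apply Lemma 3.1 to $R_k$ and $\Pi_k$. The two widths of $\Pi_k$ are the numbers $p_l({\bf v}_k)-(-s_l({\bf c}))_+$ with $l\not= k$. Let $n$ be the smaller one. In the notation (2.6),
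$$h^*=\gamma+g({\bf v}_k),\qquad m\ge n,\qquad \lambda=\min\{\kappa(h^*,n),\ \theta\rho(n)\},$$
where $\theta=\theta(\sigma_k)$. Both (3.2) and the last assertion will follow from
$$\lambda-W({\bf v}_k,{\bf c})\le\theta\rho(g).\eqno (3.3)$$

This is clear if $h^*\ge 1$ or $n\le g$. So assume $h^*<1$ and $n>g$. Then $\gamma<1$. The upper inequalities in (2.7) hold because the widths are positive. If $s_l({\bf v}_k)<s_l({\bf c})$ for some $l\not= k$, then the other width of $\Pi_k$ is less than $\sigma_k-p_l({\bf c})\le g$, a contradiction. Therefore ${\bf c}$ supports ${\bf v}_k$.

We have $\delta\le g$, and both $\gamma$ and $\gamma-\delta$ are at most $h^*$. By (2.5),
$$W({\bf v}_k,{\bf c})\ge\min\{\kappa(h^*,n),\ \rho(n)-\rho(g)\}.$$
The first entry is at least $\lambda$. For the second one,
$$\lambda-\rho(n)+\rho(g)\le\rho(g)-(1-\theta)\rho(n)\le\theta\rho(g).$$
This proves (3.3). \hfill$\Box$

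\medskip
When ${\bf c}$ has type $P_3$, we also need the slab of $L(f)$ outside $U$.

\medskip\noindent
{\bf Lemma 3.3.} {\it Suppose that $f$ has no neighbor of type $H$ with gap less than $1$. Suppose that ${\bf c}={\bf v}_3$ has the smallest value of $h$ among the neighbors of type $P$, and that $h({\bf c})<1$. Then, with $x=x({\bf c})$,
$$\vol(D(f)\cap\{z_3\le x\})\ge x^3.$$
If equality holds, this set is a corner of size $x$, up to a null set.}

\medskip\noindent
{\bf Proof.} Let $t$ be the minimum of $x$ and the largest side $p_3$ of the other neighbors. If there are none, let $t=0$. The part of $L(f)$ with $t<z_3<x$ meets no box. If $t<x$, its volume is
$$\phi(3-t)-\phi(3-x)\ge 3(x-t)>x^3-t^3.$$
So we may assume $t>0$ and prove the assertion with $t$ in place of $x$.

Let $R=\{{\bf z}\in L(f):\ z_2\ge 3-s\}$. Assume that the interior of $R$ meets no box except those of ${\bf c}$ and ${\bf v}_2$, and that $x({\bf v}_2)\ge 3-s$ if ${\bf v}_2$ exists. Put $e=p_3({\bf v}_2)$, or $e=0$ if ${\bf v}_2$ does not exist. We claim that the assertion holds provided that
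$$e\ge t\qquad\mbox{or}\qquad s\ge 2t.\eqno (3.4)$$
Indeed, $p_1({\bf v}_2)\le s-e$. If $e\ge t$, the shadow therefore contains the corner $R\cap\{z_1\ge s-t\}$, which has size $t$ and lies in $\{z_3\le t\}$. If $e<t$, it contains the corner $R\cap\{z_1\ge s-e\}$ of size $e$ and the set $R\cap\{e<z_3<t\}$. Since $\phi$ is strictly convex and $s\ge 2t$, their total volume is
$$\phi(e)+\phi(s-e)-\phi(s-t)\ge\phi(e)+\phi(2t-e)-\phi(t)>\phi(t)=t^3.$$
This proves the claim. Of course, the indices $1$ and $2$ may be exchanged in it.

\medskip\noindent
{\bf Case 1.} {\it There is no neighbor of type $H$.} If there is only one neighbor besides ${\bf c}$, we may call it ${\bf v}_2$ and take $s=3$. Otherwise we may assume that ${\bf v}_2$ lies over ${\bf v}_1$, and take
$$s=3-p_2({\bf v}_1)=h({\bf v}_1)+p_3({\bf v}_1).$$
Either $p_3({\bf v}_2)\ge t$ or $p_3({\bf v}_1)\ge t$. Since $h({\bf v}_1)\ge h({\bf c})\ge t$, condition (3.4) holds.

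\medskip\noindent
{\bf Case 2.} {\it There is a neighbor of type $H$.} Let $g'\in[1,2)$, $s_l$ and $p_l$ be its parameters. We have $p_3\le x<1$, so $s_1+s_2=g'+p_3<3$. Hence $p_2({\bf v}_1)\le s_1<p_2$, and the claim applies with $s=s_2$. It also applies with the indices $1$ and $2$ exchanged.

If (3.4) fails both times, then $t=p_3$ and $p_1,p_2>1$. The points of this neighbor's box with $0\le\tau<g'/2$ belong to the shadow. For fixed $z_3\in[0,t]$ and $\tau\in[(g'-1)/2,\ g'/2]$, the coordinate $z_1$ of a point of the box ranges over an interval of length
$$\min\{p_1,\ p_2,\ 3-z_3-\tau,\ 3-g'-t+z_3+\tau\}\ge\tfrac12.$$
These points have volume at least $6\cdot t\cdot\frac12\cdot\frac12>t^3$. \hfill$\Box$

\vspace{0.9cm}\noindent
{\large\bf 4. Octahedral Packings, The Local Inequality}

\vspace{0.4cm}\noindent
Write
$$\nu(f)=\mu(f)+W^+(f)-W^-(f).$$
This section is devoted to the following theorem.

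\medskip\noindent
{\bf Theorem 4.1.} {\it Every face satisfies $\nu(f)\ge 3$. Equality is possible only if $f$ has a neighbor of type $H$ with $g=0$ and $\max\{s_1,s_2,s_3\}\le 2$.}

\medskip
We divide the faces into three classes, treated in Lemmas 4.1--4.3.

\medskip\noindent
{\bf Lemma 4.1.} {\it Theorem $4.1$ holds if $f$ has a neighbor ${\bf c}$ of type $H$ with gap $g<1$.}

\medskip\noindent
{\bf Proof.} Order the indices so that $s_1\le s_2\le s_3$, and put $p=3-s_3$. Then $0<p\le 2$, $s_1+s_2=p+g$, $s_2<2$ and
$$Q=p(3-p)+(s_1-g)(s_2-g).\eqno (4.1)$$
The toll of ${\bf c}$ at $3$ vanishes. Its tolls $w_1$ and $w_2$ at $1$ and $2$ satisfy
$$w_l\le\kappa(g,p),\qquad w_l\le(\rho(p)-\rho(s_l))_+.\eqno (4.2)$$

Since $h({\bf v}_k)\ge 3-s_k$, the tolls of ${\bf v}_1$ and ${\bf v}_2$ vanish. The toll of ${\bf v}_3$ is at most $2-\rho(h)$, where $h=h({\bf v}_3)\ge p$. To offset it we use the extra term in Lemma 3.2. Define
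$$\omega(h)=2-\rho(h)-\tfrac32(1-h)_+^2=(1-h)_+^2\left(h+\tfrac12\right).$$
This function is nonincreasing, and $\omega(h)\le\frac12(2-\rho(h))$. Thus $G_3$ minus the toll of ${\bf v}_3$ is at least $3s_3-2-\rho(g)-\omega(p)$.

For $l=1,2$ put $T_l=3s_l-G_l+w_l$. By (3.2) and $G_l\ge 0$,
$$T_l\le w_l+\min\{3s_l,\ \rho(s_l)+\theta(s_l)\rho(g)\}.\eqno (4.3)$$
Now (3.1) gives
$$\nu(f)\ge 7+3gQ-T_1-T_2-\omega(p).$$
So we have to prove
$$T_1+T_2+\omega(p)\le 4+3gQ,\eqno (4.4)$$
with strict inequality unless $g=0$ and $p\ge 1$.

\medskip\noindent
{\bf Case 1.} $s_1\ge g$. Then $Q\ge p(3-p)$ and $s_1\le s_2\le p$. By (4.2) and (4.3),
$$T_l\le\rho(p)+\theta(p)\rho(g).$$
We have $2\theta(p)\le p(3-p)$, and $\rho(g)\le 3g$ with equality only for $g=0$. We also have $2\rho(p)+\omega(p)\le 4$, with equality only for $p\ge 1$. This proves (4.4).

\medskip\noindent
{\bf Case 2.} $s_1<g$. Then $g>0$ and $s_2>p$, so that $w_2=0$. We use $T_1\le 3s_1+\kappa(g,p)$ and consider two subcases.

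\medskip\noindent
{\bf Subcase 2.1.} $p\ge\frac35$. We use $T_2\le 2+\rho(g)$. By the concavity of $\rho$,
$$\omega(p)\le\tfrac12(2-\rho(p))\le\tfrac12(2-\rho(p+g))+\tfrac32g(1-p^2)_+.$$
Therefore
$$T_1+T_2+\omega(p)\le 2+3s_1+\rho(p+g)+\omega(p)\le 4+3s_1+\tfrac32g(1-p^2)_+.$$
On the other hand, $g(s_2-g)\le g(2-g)\le 1$, so (4.1) gives
$$3gQ\ge 3gp(3-p)-3(g-s_1).$$
Since $\frac12(1-p^2)_+<p(3-p)-1$ for $\frac35\le p\le 2$, inequality (4.4) holds strictly.

\medskip\noindent
{\bf Subcase 2.2.} $p<\frac35$. We use $T_2\le 3s_2$. Since $s_2-g\le p$, it follows from (4.1) that $Q\ge p(2-p)$. Hence
\begin{align*}
T_1+T_2+\omega(p)-3gQ&\le 3p+3g+\kappa(g,p)+\omega(p)-3gp(2-p)\\
&\le 2+\left[3p+\omega(p)+g^3-3gp(2-p)\right].
\end{align*}
The bracket is a convex function of $g\in[0,1]$. At $g=0$ it is increasing in $p$, and so it is at most $\frac95+\omega(\frac35)=1.976$. At $g=1$ it equals $1+\omega(p)-3p(1-p)\le\frac32$. Again (4.4) holds strictly. \hfill$\Box$

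\medskip\noindent
{\bf Lemma 4.2.} {\it Suppose that $f$ has no neighbor of type $H$ with gap less than $1$, but has a neighbor of type $P$ with $h<1$. Then $\nu(f)>3$.}

\medskip\noindent
{\bf Proof.} Let ${\bf c}$ be a neighbor of type $P$ with the smallest $h$. We may assume that it has type $P_3$ and sides $a=p_1({\bf c})\le b=p_2({\bf c})$. Let $x$, $g$ and $h=x+g<1$ be its parameters. Since $a+b=3-h>2$, we have $b>1$. Put $M=\max\{a,h\}$.

A neighbor of type $H$ has no positive toll here, and the toll of ${\bf c}$ is at most $2-\rho(h)$. We first show that
$$\sum_{k=1}^2\left(\mbox{toll of }{\bf v}_k-W({\bf c},{\bf v}_k)\right)\le 2-\rho(M).\eqno (4.5)$$
Let ${\bf v}={\bf v}_k$ have the parameters $x'$, $g'$ and $h'\ge h$, and put $e=p_3({\bf v})$. Its toll is at most $\kappa(h',e)$, so we may assume $h'<1$.

If $p_k({\bf c})\le h'$, then $k=1$, and the toll is at most $2-\rho(h')\le 2-\rho(M)$.

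If $p_k({\bf c})>h'$, then ${\bf v}$ does not lie over ${\bf c}$. So ${\bf c}$ lies over ${\bf v}$, and $e\le x$. With $l=3-k$, the two differences
$$s_k({\bf c})-s_k({\bf v})=3-p_k({\bf c})+x',\qquad s_l({\bf c})-s_l({\bf v})=p_k({\bf c})-h'+h-e$$
lie strictly between $0$ and $3$. Hence ${\bf v}$ supports ${\bf c}$. The parameters (2.6) of this pair are $\gamma=x-e$, $\delta=g'-g$ and
$$m\ge\min\{p_k({\bf c})-x',\ h'+e\}\ge g'+n,\qquad\mbox{where }\ n=\min\{p_k({\bf c})-h',\ e\}.$$
Both $\gamma$ and $\gamma-\delta$ are at most $h'$. For $\delta\ge 0$ we also have $\rho(m)-\rho(\delta)\ge\kappa(g',n)$. Therefore
$$W({\bf c},{\bf v})\ge\kappa(h',n).\eqno (4.6)$$
So the $k$th term in (4.5) is at most
$$\kappa(h',e)-\kappa(h',n)\le 2-\rho(p_k({\bf c})).$$
The right side is $0$ for $k=2$, and $2-\rho(M)$ for $k=1$. This proves (4.5).

Next we use Lemmas 3.2 and 3.3. Put $\theta=\theta(a+g)$, and note that $x^3=3x-\rho(x)$ and $\sigma_1+\sigma_2=3-x+g$. Bounding $\rho(\sigma_1)$ by $2$ and $\theta(\sigma_1)$ by $1$, we get
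$$\mu(f)+\sum_{k=1}^2W({\bf v}_k,{\bf c})\ge 7+3abg-\rho(x)-\rho(a+g)-\theta\rho(g).$$
Together with (4.5), this gives
$$\nu(f)\ge 3+3abg+\Delta-\theta\rho(g),\eqno (4.7)$$
where
$$\Delta=\rho(h)-\rho(x)+\rho(M)-\rho(a+g).$$

\medskip\noindent
{\bf Case 1.} $g>0$ {\it and} $a\ge h$. Then $\Delta=\kappa(x,g)-\kappa(a,g)\ge 0$. If $a\ge 1$, then $ab\ge 1\ge\theta$. If $a<1$, then
$$ab\ge a(3-2a)\ge\min\{1,4a^2\}\ge\theta.$$
Since $\rho(g)<3g$, it follows from (4.7) that $\nu(f)>3$.

\medskip\noindent
{\bf Case 2.} $g>0$ {\it and} $a<h$. Then
$$\Delta\ge F(h):=2\rho(h)-\rho(h-g)-\rho(h+g).$$
We claim that $F(h)\ge g^2\rho(g)$ for $g\le h\le 1$. If $h\le 1-g$, then $F(h)=6hg^2\ge 6g^3$. On the interval $\max\{g,1-g\}\le h\le 1$, the function $F(h)=2\rho(h)-\rho(h-g)-2$ is concave, so only the endpoints matter. We have $F(1)=g^2(3-g)\ge 2g^2$. For $g\ge\frac12$ we have
$$F(g)=2g^2+2(1-g)(g^2+2g-1)\ge 2g^2.$$
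This proves the claim.

Considering $a+g\le 1$ and $a+g\ge 1$ separately, one finds
$$\theta\le g^2+a(2-a)\le g^2+ab.$$
Hence $\theta\rho(g)<\Delta+3abg$, and $\nu(f)>3$.

\medskip\noindent
{\bf Case 3.} $g=0$. Then $\Delta\ge 0$, and (4.7) gives $\nu(f)\ge 3$. To exclude equality, consider the small cubes
$$C_\eta=(a-\eta,a)\times(b-\eta,b)\times(x-\eta,x),\qquad\eta>0.$$
If one of them lies in $D(f)$ up to a null set, then the inequality in Lemma 3.3 is strict, because a corner of size $x$ in the slab has only its apex in the plane $z_3=x$.

Otherwise a single neighbor ${\bf v}$ removes a part of positive volume from every $C_\eta$. Its gap is $0$, so ${\bf v}={\bf v}_k$ with $k\le 2$. Its box contains $(a,b,x)$, and $x({\bf v})<p_k({\bf c})$. Hence ${\bf v}$ supports ${\bf c}$ with $\gamma=\delta=0$, and $W({\bf c},{\bf v})=\rho(m)>0$. In proving (4.5) we either ignored this amount or used (4.6). In the latter case $\kappa(h',n)<\rho(n)\le\rho(m)$. So (4.5) is strict. \hfill$\Box$

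\medskip\noindent
{\bf Lemma 4.3.} {\it Suppose that $f$ has no neighbor of type $H$ with gap less than $1$, and no neighbor of type $P$ with $h<1$. Then $\nu(f)\ge 4$.}

\medskip\noindent
{\bf Proof.} All tolls vanish, so it suffices to prove $\mu(f)\ge 4$. We normalize area so that the section of $L(f)$ at height $\tau$ has area $(3-\tau)^2$. Volume is then three times the integral of area. The sides $a$ and $b$ of a neighbor of type $P$ satisfy $a+b\le 2$. Each section of its box has area at most $2ab\le a+b$.

Suppose that there is a neighbor of type $H$, with gap $g\in[1,2)$. The sum of the sides of ${\bf v}_k$ is at most $s_k$, and $s_1+s_2+s_3=3+g$. Therefore
$$\mu(f)\ge 3\int_0^{g/2}\left((3-\tau)^2-3-g\right)d\tau=27-\left(3-\tfrac g2\right)^3-\tfrac32g(3+g).$$
The right side is concave in $g$. It equals $\frac{43}8$ at $g=1$ and $4$ at $g=2$.

Suppose that there is no neighbor of type $H$. Consider a neighbor of type $P_3$ with gap $g$, and put $r=(\tau-g)_+$. The section of its box at height $\tau\le 1$ lies in
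$$\{0\le z_1\le a,\ \ 0\le z_2\le b,\ \ z_1+z_2\le 2-r\}.$$
After increasing the sides until $a+b=2$, this set has area
$$(2-r)^2-(a-r)_+^2-(b-r)_+^2\le 2-r^2.$$
So the neighbor removes a volume of at most
$$3\int_{g/2}^1(2-r^2)\,d\tau=6-3g-(1-g)_+^3\le 5.$$
There are at most three neighbors, and thus $\mu(f)\ge 19-15=4$. \hfill$\Box$

\medskip
Lemmas 4.1--4.3 prove Theorem 4.1. By Lemma 2.3 we get $\overline\mu\ge 3$. Lemma 2.1 and (1.2) now yield the first part of the Main Theorem.

\medskip\noindent
{\bf Theorem 4.2.}
$$\delta^t(O)={108\over 114}={18\over 19}.$$

\medskip\noindent
{\bf Proof of Corollary 1.1.} A code with $N$ words lifts to a periodic subset of $\mathbb{Z}^3$ with $\ell_1$-distances at least $d$. This gives a translative packing of octahedra of Euclidean volume $d^3/6$, and so $Nd^3/(6q^3)\le 18/19$.

The preimage of $\Lambda$ under (2.1) has index $38$ in $\mathbb{Z}^3$ and minimum $\ell_1$-distance $6$. Multiplying it by $k$ and reducing modulo $q$, we obtain a code which attains the bound. \hfill$\Box$

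\vspace{0.9cm}\noindent
{\large\bf 5. Octahedral Packings, The Case of Equality}

\vspace{0.4cm}\noindent
In this section $O+X$ is a periodic packing of density $18/19$. Then $\nu(f)=3$ for every face, and every positive toll is collected.

\medskip\noindent
{\bf Lemma 5.1.} {\it Every face has one of the two systems of neighbors which occur in $O+\Lambda$, as listed in Example $2.1$.}

\medskip\noindent
{\bf Proof.} By Theorem 4.1, every face has a neighbor ${\bf c}$ of type $H$ with gap $0$ and all $s_l\le 2$. Its toll at $l$ is $2-\rho(s_l)$. All neighbors of type $P$ have $h\ge 1$ and toll $0$. None of them supports another one, since for $k\not= l$ the inequalities
$$x({\bf v}_l)\ge 3-s_l\ge s_k\ge p_l({\bf v}_k)$$
contradict (2.7).

Thus every supporting pair has $\delta\le 0$. If its amount $W$ is positive, this amount is a toll of a neighbor of type $H$ on another face. So $\delta=0$ and $W=2$. In particular, a toll with $0<s_l<1$ would be positive and could not be collected. Hence $s_l=0$ or $1\le s_l\le 2$ for each $l$.

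Up to null sets, $D(f)$ is the disjoint union of the three sets $D(f)\cap R_l$. By (3.2),
$$\vol(D(f)\cap R_l)+W({\bf v}_l,{\bf c})\ge G_l\ge 3s_l-\rho(s_l).\eqno (5.1)$$
Since $\nu(f)=3$, equality holds throughout (5.1). We use the fact that $\phi(s)\ge 3s-2$, with equality only for $s=1$.

Let $s_l\ge 1$. If ${\bf v}_l$ does not exist, equality gives $s_l=1$. Suppose that it exists and has sides $a$ and $b$. Then $a+b=s_l$. Otherwise either $g({\bf v}_l)>0$ or $x({\bf v}_l)>3-s_l$, and in both cases $\Pi_l$ would contain a part of the shadow of positive volume. It follows that ${\bf c}$ supports ${\bf v}_l$ with $\gamma=\delta=0$, so that $W({\bf v}_l,{\bf c})=2$. Equality in (5.1) now reads
$$\phi(a)+\phi(b)=(3a-2)+(3b-2).$$
Hence $a=b=1$ and $s_l=2$. As $s_1+s_2+s_3=3$, the lemma follows. \hfill$\Box$

\medskip\noindent
{\bf Theorem 5.1.} {\it After a translation and a permutation of the coordinates, $X=\Lambda$.}

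\medskip\noindent
{\bf Proof.} Fix ${\bf u}\in X$ and return to the original indices. Let $s_{jl}$ and $s'_{jl}$ be the numbers $s_l$ for the neighbors of type $H$ of the faces $({\bf u},j,1)$ and $({\bf u},j,-1)$, respectively. For each $j$ they are $1,1,1$ or a permutation of $0,1,2$.

Suppose that $s_{jk}=0$. The corresponding toll is collected by a face which has ${\bf u}$ as its neighbor of type $P_j$. So $({\bf u},k,1)$ has a neighbor of type $P_j$, and $s_{kj}=2$ by Lemma 5.1. Consequently, the rule $\pi(j)=k$ defines a permutation of the set of those $j$ whose row is not $1,1,1$. It has no cycle of length $1$ or $2$. Thus $\pi$ is empty, a $3$-cycle or a $4$-cycle. In the same way the numbers $s'_{jl}$ define a permutation $\pi'$.

Let $j\not= l$. The packing condition for the neighbors of type $H$ of $({\bf u},j,1)$ and $({\bf u},l,-1)$ says that
$$s_{jl}=0,\quad\mbox{or}\quad s'_{lj}=0,\quad\mbox{or}\quad s_{ji}+s'_{li}\ge 3\ \mbox{ for some }i\not= j,l.\eqno (5.2)$$
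So $\pi$ and $\pi'$ are not both empty. Taking $l=\pi'(j)$, so that $s'_{lj}=2$, we obtain
$$\pi(j)=\pi'(j)\quad\mbox{or}\quad\pi(i)=j,\qquad\mbox{where $i$ is defined by }s'_{li}=1.\eqno (5.3)$$
In particular, if one of the two permutations is nonempty, then so is the other.

Suppose that $\pi'=(1\,2\,3)$. Then $i=4$ in (5.3). If $\pi(4)=j$, applying (5.3) to $\pi'^{-1}(j)$ gives a second preimage of $j$ under $\pi$, which is impossible. Hence $\pi=\pi'$. By symmetry, the same holds whenever $\pi$ is a $3$-cycle.

Suppose that both are $4$-cycles, say $\pi'=(1\,2\,3\,4)$. By (5.3), $\pi$ agrees with $\pi'$ at $j$ or at $j-1$, for every $j$ modulo $4$. So they agree on $\{1,3\}$ or on $\{2,4\}$, and therefore $\pi=\pi'$. But then (5.2) fails for $j=1$ and $l=3$.

Thus $\pi=\pi'$ is a $3$-cycle $\pi_{\bf u}$. After permuting the coordinates, $\pi_{\bf u}=(1\,2\,3)$. Then $X$ contains ${\bf u}\pm{\bf b}$ for each of the three vectors ${\bf b}$ in (2.2). The point ${\bf u}$ is a neighbor of type $H$ of a face of ${\bf u}\pm{\bf b}$, with the same numbers $s_l$. These numbers determine the $3$-cycle, so $\pi_{{\bf u}\pm{\bf b}}=\pi_{\bf u}$. By induction, ${\bf u}+\Lambda\subseteq X$.

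Any further point of $X$ would give a second such coset, disjoint from the first, and the density would exceed $18/19$. Hence $X={\bf u}+\Lambda$. \hfill$\Box$

\medskip
Theorems 4.2 and 5.1 together prove the Main Theorem.

\end{document}
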